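\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem*{theorem*}{Theorem}
\newtheorem{Corollary}{Corollary}
\renewcommand{\theCorollary}{\Alph{Corollary}}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Remark}[Lemma]{Remark}
\newtheorem{Notation}[Lemma]{Notation}
\newtheorem{Assumptions}[Lemma]{Assumptions}
\setlist[enumerate]{nosep,label=$(\alph*)$}
\setlist[itemize]{nosep,label=$\square$}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\C}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\ot}{\otimes}
\newcommand{\ov}{\overline}
\newcommand{\op}{\mathrm{op}}
\newcommand{\step}[1]{\par\smallskip\textit{#1}}
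\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}

\title{First Cohomology with Regular Coefficients\\ and Stallings' Theorem for Rigid $C^*$-Tensor Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A finitely generated rigid $C^*$-tensor category is shown to have more than one end if and only if, up to Morita equivalence, it is an amalgamated free product or an HNN extension over a fusion category. This determines which finitely generated discrete quantum groups have non-zero first cohomology with regular coefficients. It also implies that the principal graph of a maximal subfactor has at most one end and that torsion-free discrete quantum groups of cohomological dimension one are free groups.
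\end{abstract}

\section{Introduction}

\subsection{Background and context}
In \cite{St68,St71}, Stallings proved that a finitely generated group $\Gamma$ has more than one end, or equivalently that $H^1(\Gamma,\C[\Gamma])\neq0$, precisely if it splits over a finite subgroup. With the work of Swan \cite{Sw} and Dunwoody \cite{Du}, this shows that torsion-free groups of cohomological dimension one are free.

The constructions in that theorem have counterparts for discrete quantum groups and subfactors. They include Wang's free products \cite{Wa}, Fima and Freslon's graphs of quantum groups \cite{FF} and the free compositions of Bisch and Jones \cite{BJ}. Free compositions can sometimes be recognized from the second relative commutant (see \cite{Liu}). However, as far as I know, it has been open whether ends or first cohomology force a splitting, and whether a torsion-free discrete quantum group of cohomological dimension one must be a group. The difficulty is that Stallings' proof intersects a set of vertices with its translates. The translate of a set of irreducible objects by a non-invertible object is no longer a set. It is a family of projections, and it might conceivably have a smaller boundary than any set.

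The present article settles both questions. In related work, Mang \cite{Ma} computed the first cohomology with \emph{trivial} coefficients for all unitary easy quantum groups without classifying them: cocycles are the solutions of a system of linear equations indexed by intertwiners, and this system can be studied for all categories at once. Here, a similar system appears for \emph{regular} coefficients. The equations then become homogeneous outside a finite set, and their solutions form an algebra of finite index. These algebras supply the Morita equivalences by which any family of projections arising in Stallings' argument can be compared with an honest set of vertices.

Several ideas are borrowed. Cuts of minimal boundary and the passage from a nested cut to a splitting are due to Stallings. Adding edges to exclude crossings goes back to Bergman \cite{Be}, and Lemma~\ref{lem:finite} is an analog of a finiteness result of Thomassen and Woess \cite{TW}. That extremal minimizers have large stabilizers is Hamidoune's principle \cite{Ha}, linearized in \cite{BSZ}. The maximal-rank argument in Lemma~\ref{lem:tight} is in the style of Flanders \cite{Fl}, and Lemma~\ref{lem:star}\,(a) is a form of Liu's criterion for biprojections \cite{Liu}.

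\subsection{Main result}
Let $\cC$ be a rigid $C^*$-tensor category with simple unit, generated by a self-conjugate object $U$. For any irreducible Q-system $Q$ in $\cC$, the \emph{fusion graph} of $Q$ has the irreducible right $Q$-modules as vertices, with $X$ and $X'$ adjacent if $X'$ is contained in $U\ot X$. Call $\cC$ \emph{multi-ended} if for some $Q$ this graph has more than one end. That does not depend on $U$. The categories of $Q$-bimodules are the categories \emph{Morita equivalent} to $\cC$. One has to allow $Q\neq\one$: the fusion graph of $\Rep O_2$ itself has one end, although $\Rep O_2$ is Morita equivalent to the infinite dihedral group.

Let $\cF$ be a fusion subcategory of a rigid $C^*$-tensor category $\cD$ and let $\cV_{\alpha\beta}$, for $\alpha,\beta\in\{+,-\}$, be full subcategories closed under sums and subobjects. A \emph{letter of type $(\alpha,\beta)$} is an irreducible object of $\cV_{\alpha\beta}$ outside $\cF$. A \emph{reduced word} is a product $V_1\ot\dots\ot V_n$, $n\geq1$, of letters of types $(\alpha_i,\beta_i)$ with $\alpha_{i+1}=-\beta_i$ for $i<n$. These data are a \emph{splitting of $\cD$ over $\cF$} if
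\begin{enumerate}[label=(S\arabic*)]
\item $\cV_{\alpha\beta}\ot\cV_{\beta\gamma}\subseteq\cV_{\alpha\gamma}$, $\ov{\cV_{\alpha\beta}}=\cV_{\beta\alpha}$, $\cF\subseteq\cV_{\alpha\alpha}$ and $\cF\cap\cV_{+-}=0$,
\item the $\cV_{\alpha\beta}$ generate $\cD$,
\item no reduced word contains the unit object,
\item either $\cV_{+-}=0$ and $\cV_{++}\neq\cF\neq\cV_{--}$ (\emph{amalgam type}) or $\cV_{+-}\neq0$ (\emph{HNN type}).
\end{enumerate}
In the amalgam case, $\cD$ is the free product of $\cV_{++}$ and $\cV_{--}$ amalgamated over $\cF$. An HNN extension of a group $H$ with stable letter $t$ corresponds to $\cV_{++}=H$, $\cV_{+-}=Ht$ and $\cV_{--}=t^{-1}Ht$.

\begin{theorem*}
For any finitely generated rigid $C^*$-tensor category $\cC$ with simple unit, the following are equivalent:
\begin{enumerate}[label=$(\arabic*)$]
\item $\cC$ is multi-ended.
\item Some category Morita equivalent to $\cC$ has a splitting over a fusion subcategory.
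\end{enumerate}
If $\cC=\Rep G$ for a compact matrix quantum group $G$, they are also equivalent to:
\begin{enumerate}[label=$(\arabic*)$,start=3]
\item $H^1\bigl(\widehat G,\C[\widehat G]\bigr)\neq0$.
\end{enumerate}
\end{theorem*}

\begin{Corollary}\label{cor:A}
If an irreducible finite-index subfactor $N\subseteq M$ has no proper intermediate subfactor, then the category generated by the $N$-$N$-bimodule $L^2(M)$ is not multi-ended. In particular, the principal graph has at most one end.
\end{Corollary}

The dual $\widehat G$ of a compact quantum group $G$ is \emph{torsion-free} if every finite-dimensional ergodic $G$-$C^*$-algebra is the algebra of operators on an irreducible representation \cite{Me}. Equivalently, every irreducible Q-system in $\Rep G$ is of the form $Y\ot\ov Y$ \cite{AD}. The Kac property is not assumed anywhere.

\begin{Corollary}\label{cor:B}
Let $\widehat G$ be finitely generated and torsion-free with $H^1\bigl(\widehat G,\C[\widehat G]\bigr)\neq0$. Then $\Rep G$ itself splits over the trivial category, and the reduced words list its non-trivial irreducible objects without repetition. Thus, $\widehat G$ is a non-trivial free product or is of HNN type.
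\end{Corollary}

\begin{Corollary}\label{cor:C}
Any torsion-free discrete quantum group of cohomological dimension at most one is a free group.
\end{Corollary}

\subsection{Structure of the article}
Five sections follow the introduction.
\begin{itemize}
\item Section~\ref{sec:bim} recalls facts on bimodules and introduces cuts of fusion graphs.
\item Section~\ref{sec:coh} studies the cocycle equations and proves that (1) and (3) are equivalent.
\item Section~\ref{sec:fields} defines the cost of a family of projections.
\item Section~\ref{sec:key} contains the central inequality, which compares such families with cuts.
\item Section~\ref{sec:split} constructs the splitting and completes all proofs.
\end{itemize}

\subsection{Notation}
Bimodules are Hilbert bimodules of finite index over $\mathrm{II}_1$ factors, $\ot$ is the relative tensor product and $d$ the intrinsic dimension. We write $Y\prec X$ if $Y$ embeds into $X$. The symbols $\Hom$ and $\End$ refer to bimodule maps, and $\Hom_\ell$ and $\End_\ell$ to bounded left module maps. The normalized trace on $\End_\ell(X)$ is $\tr$, and $\rk(a)$ is the trace of the support of $a$. ``Almost all'' means all but finitely many.

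For a compact quantum group $G$, let $A=\C[\widehat G]$ be its Hopf $*$-algebra, with counit $\epsilon$ and Haar state $h$. Then $H^1(\widehat G,A)=\operatorname{Ext}^1_A(\C,A)$, taken in right modules. It is the space of linear maps $\eta\colon A\to A$ with $\eta(ab)=\epsilon(a)\eta(b)+\eta(a)b$ modulo the maps $a\mapsto ba-\epsilon(a)b$. The cohomological dimension is the projective dimension of $\C$.

\section{Bimodules and fusion graphs}\label{sec:bim}

\subsection{Roots}
\begin{Assumptions}
Let $\cC$ be as in the theorem. By \cite{BHP}, any countably generated rigid $C^*$-tensor category with simple unit is a full subcategory of the bimodules over some $\mathrm{II}_1$ factor $N$. Fix such a realization of $\cC$.
\end{Assumptions}

\begin{Definition}
A \emph{root} is a $\mathrm{II}_1$ factor $P$ together with an irreducible $N$-$P$-bimodule $m_P$ such that $m_P\ot\ov{m_P}\in\cC$. For roots $P$ and $Q$, let $\cC(P,Q)$ consist of the subbimodules of $\ov{m_P}\ot X\ot m_Q$ for $X\in\cC$, and let $\Irr(P,Q)$ be its set of irreducible objects up to isomorphism.
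\end{Definition}

The following facts are standard (see \cite{Bi,Lo,NT}). In them, $X$, $Y$ and $V$ are irreducible.
\begin{itemize}
\item If $Y\prec X\ot V$, then each of $d(X)$, $d(Y)$ and $d(V)$ is at most the product of the other two. Taking adjoints and bending $V$ gives a multiple of an anti-unitary map $s\mapsto s^\dagger$ from $\Hom(Y,X\ot V)$ to $\Hom(X,Y\ot\ov V)$.
\item On bimodule endomorphisms of a tensor product of irreducibles, $\tr$ is the normalized categorical trace.
\item For $V\in\Irr(P,Q)$, the inclusion $Q\subseteq M_V:=\End_\ell(V)^\op$ is irreducible of index $d(V)^2$, and $L^2(M_V)\cong\ov V\ot V$. Any von Neumann algebra between $Q$ and $M_V$ is a root, and so is any amplification of a root.
\item Irreducible Q-systems in $\cC$ correspond to irreducible inclusions $N\subseteq P$ with $L^2(P)\in\cC$. Their categories of right modules and of bimodules are $\cC(N,P)$ and $\cC(P,P)$. Up to amplification, every root arises in this way.
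\end{itemize}

\begin{Lemma}\label{lem:star}
Let $P\subseteq M$ be an irreducible inclusion of finite index.
\begin{enumerate}
\item For any algebra $B$ with $P\subseteq B\subseteq M$, the closure of $B$ in $L^2(M)$ contains $B^*$.
\item For any irreducible $P$-$P$-bimodule $Z\prec L^2(M)$, there is $n\geq1$ with $\one\prec Z^{\ot n}$.
\item For any two such bimodules $Z$ and $Z'$, some summand of $Z\ot Z'$ embeds into $L^2(M)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(a) The projection $e$ onto the closure lies in the basic construction and commutes with $P$. Hence, its expectation onto $M$ is a scalar. For $g\in B$ we have $ge=ege$, and thus $\|eg(1-e)\|_2^2=\|eg\|_2^2-\|ge\|_2^2=0$. So $g^*$ preserves the range of $e$, which contains $1$.

(b) The space $Z\cap M$ is dense in $Z$. By (a), applied to the algebra generated by $P$ and $Z\cap M$, there is $k\geq0$ with $\ov Z\prec Z^{\ot k}$.

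(c) The join of the range projections of the elements of $Z'\cap M$ commutes with $P$ and therefore is $1$. Hence, multiplication is non-zero on $Z\ot Z'$.
\end{proof}

\subsection{Frames and cuts}
\begin{Definition}
A \emph{frame} consists of finitely many roots $N_1,\dots,N_k$, its \emph{left roots}, and a finite family $\cU$ of elements of $\bigcup_{i,j}\Irr(N_i,N_j)$ which is invariant under conjugation and generates all $\cC(N_i,N_j)$. Repetitions are allowed. Let $u:=\max_{U\in\cU}d(U)$.

For any root $P$, the graph $\Gamma_P$ has the vertex set $\bigsqcup_i\Irr(N_i,P)$, with $X$ and $X'$ adjacent if $X'\prec U\ot X$ for some $U\in\cU$. It is connected and locally finite. A \emph{cut} at $P$ is a partition $E=(E^+,E^-)$ of the vertices into two infinite sets joined by only finitely many edges. The endpoints of those edges are its \emph{boundary vertices}. The \emph{side} $\sigma(X)$ of a vertex is defined by $X\in E^{\sigma(X)}$.
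\end{Definition}

\begin{Remark}\label{rem:frame}
If $E$ is a cut, then for any $W\in\cC(N_i,N_j)$ and almost all $X$ every summand of $W\ot X$ is on the side of $X$. Hence, $E$ restricts to a cut for any frame with fewer left roots. It also extends to any new left root $R$: fix $m\in\Irr(N_1,R)$ and put each $X\in\Irr(R,P)$ on the side of some summand of $m\ot X$. In particular, for any frame, $\cC$ is multi-ended if and only if there is a cut at some root.
\end{Remark}

\section{First cohomology and locally constant families}\label{sec:coh}

\subsection{The equations}
Fix a frame, a root $P$ and a connected set $D$ of vertices of $\Gamma_P$. Call a family $(a_X)_{X\in D}$ with $a_X\in\End_\ell(X)$ \emph{locally constant} if
\begin{equation}\label{eq:lc}
(1_U\ot a_X)\,t=t\,a_{X'}\qquad\text{for all } X,X'\in D,\ U\in\cU,\ t\in\Hom(X',U\ot X).
\end{equation}
Let $P_D$ be the opposite of the algebra of these families.

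\begin{Lemma}\label{lem:PD}
\begin{enumerate}
\item $P_D$ is a root, and $P\subseteq P_D\subseteq M_X$ for each $X\in D$. Write $X^D$ for $X$ regarded as a right $P_D$-module.
\item If $D$ is infinite and contains almost all vertices and if $P_D\neq P$, then there is a cut at $P_D$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(a) The solutions of \eqref{eq:lc} form a weakly closed algebra containing the right action of $P$. Taking adjoints in \eqref{eq:lc} and bending $U$ yields the equations for $(a_X^*)$ and $\Hom(X,\ov U\ot X')$. So the algebra is self-adjoint. Evaluation at $X$ is injective because $D$ is connected.

(b) By \eqref{eq:lc}, the maps $t$ are $P_D$-linear. Therefore, only finitely many edges leave the infinite set $\{X^D\mid X\in D\}$. For $X,X'\in D$ we have $\Hom(X\ot L^2(P_D),X'^D)\cong\Hom(X,X')$. By comparison of dimensions, $X\ot L^2(P_D)$ thus has a summand outside that set. Each such summand arises from only finitely many $X$. So the complement is infinite as well.
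\end{proof}

\subsection{Conclusions for quantum groups}
\begin{Proposition}\label{prop:coh}
If $\cC=\Rep G$, then $H^1(\widehat G,A)\neq0$ if and only if $\cC$ is multi-ended.
\end{Proposition}
\begin{proof}
Use a frame whose only left root is $N$. Identify any linear functional $\omega$ on $A$ with the family of matrices $\omega_X=(\mathrm{id}\ot\omega)(X)$, where $X$ runs over the irreducible representations. The finitely supported functionals are those of the form $h(b\,\cdot)$, and $b\in A$ is unique. Call $\omega$ \emph{almost invariant} if $\omega(a\,\cdot)-\epsilon(a)\omega$ is finitely supported for each $a\in A$. Equivalently, $\omega_{U\ot X}=1\ot\omega_X$ for all $U\in\cU$ and almost all $X$.

The formula $h(\eta(a)\,\cdot)=\omega(a\,\cdot)-\epsilon(a)\omega$ assigns a cocycle $\eta$ to each almost invariant $\omega$. Every cocycle arises in this way, from $\omega=h\circ\eta$. It is a coboundary if and only if $\omega_X$ is one fixed scalar for almost all $X$.

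\step{Step 1.} Suppose that $\omega$ defines a non-zero class. If $\Gamma_N$ has more than one end, we are done. Otherwise, there is an infinite connected set $D$, containing almost all vertices, on which $\omega$ is a non-scalar solution of \eqref{eq:lc}, now read in the Hilbert spaces of the representations. Regard $\omega_X$ as a vector in $\ov X\ot X$. By Frobenius reciprocity, the two sides of \eqref{eq:lc} are the images of $\omega_X$ and $\omega_{X'}$ under intertwiners into $\ov{X'}\ot U\ot X$. Hence, the solution space is a representation of $G$ which embeds into each $\ov X\ot X$, $X\in D$. It has a non-trivial irreducible summand $W$, since $\omega$ is not scalar.

We obtain non-zero $s_X\in\Hom(X\ot W,X)$ with $(1\ot s_X)(t\ot1)=t\,s_{X'}$. Now read these as bimodule maps. For any bounded vector $w\in W$, the operators $\xi\mapsto s_X(\xi\ot w)$ are locally constant. Thus, $W\prec L^2(N_D)$, and Lemma~\ref{lem:PD}\,(b) provides a cut.

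\step{Step 2.} Conversely, let $E$ be a cut at $P$ and let $V\in\Irr(N,P)$. Let $p_X\in\End(X\ot V)$ project onto the summands in $E^+$. Then $p_X\ot1_{\ov V}$ is a morphism of $\cC$. Its slices by the functionals on the operators of the representation $V\ot\ov V$ are almost invariant families. If all of them defined coboundaries, then $p_X\ot1=1_X\ot z$ for one $z$ and almost all $X$. As $V$ is irreducible, $p_X$ would be $0$ for almost all $X$ or $1$ for almost all $X$. That is impossible because $E^+$ and $E^-$ are infinite.
\end{proof}

\section{Fields of projections and their costs}\label{sec:fields}
Throughout Sections~\ref{sec:fields} and~\ref{sec:key}, a frame is fixed.

\subsection{The cost}
\begin{Definition}
Let $P$ be a root and $V$ a left $P$-module of finite non-zero dimension. A \emph{field} on $V$ is a family $p$ of projections $p_X\in\End_\ell(X\ot V)$ indexed by the vertices of $\Gamma_P$. It is extended to reducible $X$ by direct sums. Let
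\[
\partial_Up(X):=p_{U\ot X}-1_U\ot p_X,\qquad c(p):=\sum_{U\in\cU}\sum_X d(U)\,d(X)^2\rk(\partial_Up(X)),
\]
where the sum runs over composable pairs. Call $c(p)$ the \emph{cost} of $p$, and call $X$ a \emph{boundary vertex} of $p$ if some $\partial_Up(X)$ is non-zero. The cost $c(E)$ of a cut is that of the indicator function of $E^+$, a field on $L^2(P)$.
\end{Definition}

Fields form a complete lattice. We identify projections with their ranges.

\begin{Lemma}\label{lem:cost}
\begin{enumerate}
\item $c(1-p)=c(p)$ and $c(p\wedge q)+c(p\vee q)\leq c(p)+c(q)$. Both statements hold term by term.
\item If $\varphi\in\Hom_\ell(V',V)$ is injective with dense range, then the field $\varphi^{-1}p$ of preimages under $1\ot\varphi$ has the same traces and the same cost as $p$.
\item Any set of fields which is closed under non-empty meets and joins and contains a field of finite cost has a largest element of minimal cost.
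\end{enumerate}
\end{Lemma}
\begin{proof}
Any two projections satisfy
\begin{equation}\label{eq:rank}
\rk(e-f)=2\tr(e\vee f)-\tr e-\tr f=\tr e+\tr f-2\tr(e\wedge f).
\end{equation}
Now (a) follows from $(e\wedge e')\vee(f\wedge f')\leq(e\vee f)\wedge(e'\vee f')$ and the modularity of $\tr$. Part (b) holds because taking preimages preserves traces and meets and commutes with $1_U\ot(\cdot)$.

(c) The rank is lower semicontinuous under bounded strong convergence. So $c$ is lower semicontinuous along monotone nets. Let $m$ be the infimum and choose $p_n$ with $c(p_n)\leq m+2^{-n}$. By (a), $c(p_n\vee\dots\vee p_l)\leq m+2^{1-n}$. Thus, $\bigwedge_n\bigvee_{l\geq n}p_l$ is a minimizer. By (a) again, finite joins of minimizers are minimizers, and hence so is the join of all of them.
\end{proof}

\subsection{Equivariant fields}
Let $V\in\cC(P,Q)$ be a tensor product of irreducibles. A field $p$ on $V$ is \emph{equivariant} if each $p_X$ is a bimodule map. It then amounts to a family of subspaces $p_{X,Y}\subseteq\Hom(Y,X\ot V)$. Let $r(U,X,Y)$ be the ordinary rank of $\partial_Up(X)$ on $\Hom(Y,U\ot X\ot V)$. Then
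\begin{equation}\label{eq:cost}
c(p)=\frac1{d(V)}\sum_{U,X,Y}d(X)\,d(Y)\,r(U,X,Y).
\end{equation}
For irreducible $W$, the field $p\ot1_W$ on $V\ot W$ clearly has the same cost as $p$.

\begin{Lemma}\label{lem:equi}
Let $V$ be irreducible, let $p$ be an equivariant field on $V$ and let $f(X):=\tr p_X$.
\begin{enumerate}
\item $p$ has at most $u\,c(p)$ boundary vertices.
\item The \emph{reflection} $p^\dagger$, the field on $\ov V$ given by $p^\dagger_{Y,X}:=(p_{X,Y})^\dagger$, satisfies $(1-p)^\dagger=1-p^\dagger$ and $c(p^\dagger)=c(p)$. Its boundary vertices are the $Y$ for which some $r(U,X,Y)$ is non-zero.
\item If $X'$ is adjacent to $X$, then $f(X')=f(X)$ unless $X$ is a boundary vertex. If $f(X)>0$, then in any case $f(X')\leq(1+u\,c(p))f(X)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(a) If $Y\prec U\ot X\ot V$, then $d(V)\leq u\,d(X)d(Y)$. So each non-zero term of \eqref{eq:cost} contributes at least $1/u$.

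(b) The ranges of $p_{U\ot X}$ and $1\ot p_X$ in $\Hom(Y,U\ot X\ot V)$ are spanned, respectively, by the maps $(t\ot1)s$ with $s\in p_{X',Y}$ and by the maps $(1\ot s)t$ with $s\in p_{X,Y'}$. Taking adjoints and bending $U$ and $V$ carries these to the ranges of $1\ot p^\dagger_Y$ and $p^\dagger_{\ov U\ot Y}$ in $\Hom(X,\ov U\ot Y\ot\ov V)$. By \eqref{eq:rank}, the number $r(U,X,Y)$ for $p$ equals the number $r(\ov U,Y,X)$ for $p^\dagger$.

(c) Let $t\colon X'\to U\ot X$ be an isometry. The partial trace of $p_X$ over $V$ is the scalar $f(X)$. Hence, $f(X')-f(X)=\tr\bigl((t^*\ot1)\partial_Up(X)(t\ot1)\bigr)$. This proves the first claim and the estimate
\[
|f(X')-f(X)|\leq\frac{d(U)d(X)}{d(X')}\rk(\partial_Up(X))\leq\frac{u\,c(p)}{d(X)^2}.
\]
Any $Y\prec X\ot V$ has $d(Y)\geq d(V)/d(X)$. So $f(X)>0$ implies $f(X)\geq d(X)^{-2}$.
\end{proof}

\begin{Lemma}\label{lem:flag}
Let $p$ be equivariant on $V=W_0\oplus\dots\oplus W_n$, where the $W_j$ are irreducible. Let $p^j_X$ be the image in $X\ot W_j$ of $p_X\cap(X\ot(W_0\oplus\dots\oplus W_j))$. Then $\sum_jd(W_j)\,c(p^j)\leq d(V)\,c(p)$.
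\end{Lemma}
\begin{proof}
Filter each $\Hom(Y,U\ot X\ot V)$ accordingly. The two subspaces entering \eqref{eq:cost} for $p^j$ are the $j$-th graded pieces of the two subspaces $S$ and $S'$ entering it for $p$. Since $\operatorname{gr}S+\operatorname{gr}S'\subseteq\operatorname{gr}(S+S')$, the claim follows from \eqref{eq:rank}.
\end{proof}

\section{Comparing fields with cuts}\label{sec:key}

\begin{Definition}
A field is \emph{proper} if it is an equivariant field on an irreducible bimodule, has finite cost, vanishes at infinitely many vertices and is non-zero at infinitely many. If $p$ is a proper field on $T$, then a vertex $X$ is \emph{tight} if $\tr p_X=d(T)^{-2}$. The field is \emph{tight} if it has infinitely many tight vertices.
\end{Definition}

At a tight vertex $X$, the range $Y_X$ of $p_X$ has dimension $d(X)/d(T)$, the least possible for a summand of $X\ot T$. Therefore,
\begin{equation}\label{eq:tight}
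Y_X\text{ is irreducible},\qquad X\cong Y_X\ot\ov T,\qquad p^\dagger_{Y_X}=1.
\end{equation}

\subsection{Making a field tight}
Removing the boundary vertices of a proper field $p$ leaves finitely many connected components, and $\tr p_X$ is constant on each. So there is an infinite component on which $p$ is non-zero. Call any such component a \emph{branch} of $p$.

\begin{Lemma}\label{lem:tight}
For any proper field $p$ and any branch $D$ of $p$, there is a tight field $\tilde p$ on some $T$ such that $c(\tilde p)\leq c(p)$ and $d(T)\leq d(X)$ for all $X\in D$.
\end{Lemma}
\begin{proof}
Let $p$ be a field on $V\in\Irr(P,Q)$ and let $H$ be $L^2(P_D)$ as a $P$-$P_D$-bimodule. It is irreducible, and $X=X^D\ot\ov H$ for $X\in D$. In particular, $d(H)\leq d(X)$. After amplifying $Q$, we may assume that $V$ and $H$ have the same dimension over $P$.

Embed $V$ into $L^2(P)^{\oplus n}$ as a left module. The matrix entries of $(p_X)_{X\in D}$ then satisfy \eqref{eq:lc}. Hence, there is a non-zero projection $b\in\End_\ell(\ov H\ot V)$ with $p_X=1_{X^D}\ot b$ for all $X\in D$. Let $R\colon L^2(P_D)\to\ov H\ot H$ be the coevaluation and $e$ the projection onto its range. By the conjugate equations, $\varphi\mapsto(1\ot\varphi)R$ is a bijection from $\Hom_\ell(H,V)$ to $\Hom_\ell(L^2(P_D),\ov H\ot V)$. Consequently,
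\[
\mathfrak b:=\{\varphi\in\Hom_\ell(H,V)\mid(1-b)(1\ot\varphi)R=0\}
\]
is a non-zero Banach space. It is invariant under the right actions of $P_D$ on $H$ and of $Q$ on $V$.

\step{Step 1. Some $\varphi\in\mathfrak b$ is injective with dense range.} The rank is bounded and lower semicontinuous on $\mathfrak b$. By Baire's theorem, it has a point of continuity $\varphi$. Let $k$ and $l$ be the projections onto the kernels of $\varphi$ and $\varphi^*$. They have the same trace. For any $\psi\in\mathfrak b$, as $t\to0$,
\[
(\varphi+t\psi)(1-k+t^{-1}k)\longrightarrow\varphi+\psi k
\]
in norm, and the limit has rank $\rk(\varphi)+\rk(l\psi k)$. Continuity forces $l\psi k=0$. By the invariance of $\mathfrak b$, we may replace $k$ and $l$ in this equation by the joins of their conjugates under the unitaries of $P_D$ and $Q$, respectively. If $k\neq0$, both joins are $1$ by irreducibility, contradicting $\mathfrak b\neq0$. Thus, $k=0$ and $l=0$.

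\step{Step 2. Minimization.} Call a field $q$ on $H$ \emph{admissible} if it vanishes wherever $p$ does and if there is a projection $b'\geq e$ in $\End_\ell(\ov H\ot H)$ with $q_X=1_{X^D}\ot b'$ for all $X\in D$. The field $\varphi^{-1}p$ is admissible and has cost $c(p)$. By Lemma~\ref{lem:cost}\,(c), there is a largest admissible field $\tilde p$ of minimal cost. Let $\tilde b$ be its projection and let
\[
L:=\{g\in\End_\ell(H)\mid(1-\tilde b)(1\ot g)R=0\}.
\]
This is a weakly closed subspace containing the right action of $P_D$.

\step{Step 3. $L$ is the stabilizer of $\tilde p$.} If $1\ot g$ maps the range of each $\tilde p_X$ into itself, then $g\in L$ because $\tilde b\geq e$. Conversely, let $g\in L$. For small $t\neq0$, the element $g_t=1+tg$ of $L$ is invertible. Then $g_t^{-1}\tilde p$ is admissible of minimal cost, so that $g_t^{-1}\tilde p\leq\tilde p$. The traces agree, so equality holds. Hence, $g$ preserves the ranges of $\tilde p$. In particular, $L$ is an algebra.

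\step{Step 4. Conclusion.} The identification $\ov H\ot H\cong L^2(M_H)$ carries $(1\ot g)R(1)$ to a fixed multiple of $g$. The range of $\tilde b$ is spanned by the ranges of left module maps from $L^2(P_D)$, that is, of the maps $(1\ot g)R$ with $g\in L$. So it is the closure of $L$, and $L$ is its intersection with $M_H$. By Lemma~\ref{lem:star}\,(a), $B:=L^\op$ is a von Neumann algebra between $P_D$ and $M_H$.

Let $T$ be $H$ as a $P$-$B$-bimodule. Then $T$ is irreducible, $d(T)\leq d(H)$, and $\tilde p$ is equivariant on $T$. For any $X\in D$, finally, $\tr\tilde p_X=\tr\tilde b=[M_H:B]^{-1}=d(T)^{-2}$.
\end{proof}

\subsection{Bounding the dimension}
\begin{Lemma}\label{lem:bound}
For any $C$ there is $C'$ with the following property. For any proper field $p$ with $c(p)\leq C$, there is a tight field of cost at most $c(p)$ on some $T$ with $d(T)\leq C'$.
\end{Lemma}
\begin{proof}
By Lemma~\ref{lem:tight}, we may assume that $p$ is tight on some $T_0$. Let $f(X):=\tr p_X$ and fix an integer $K\geq1+uC$.

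\step{Step 1. Truncation.} As $f$ is not constant, each of its values is attained at a boundary vertex. By Lemma~\ref{lem:equi}\,(a), it has fewer than $K$ values. So there is $\theta=K^jd(T_0)^{-2}$ with $0\leq j<K$ such that $f$ has no value in $(\theta,K\theta]$. By Lemma~\ref{lem:equi}\,(c), no vertex with $0<f\leq\theta$ is adjacent to one with $f>\theta$.

Let $p'_X:=p_X$ if $f(X)\leq\theta$ and $p'_X:=0$ otherwise. Then $\partial_Up'(X)$ equals $\partial_Up(X)$ if $0<f(X)\leq\theta$, is a subprojection of it if $f(X)=0$, and vanishes if $f(X)>\theta$. Thus, $p'$ is tight and $c(p')\leq c(p)$.

\step{Step 2. Reflection.} Suppose that $r(U,X,Y)\neq0$ for $p'$. Then $Y$ embeds into the range of $p'_{U\ot X}$ or of $1\ot p'_X$, whence $d(Y)\leq\theta u\,d(X)d(T_0)$. Moreover, $d(X)d(Y)\leq C\,d(T_0)$ by \eqref{eq:cost}. Together, these give $d(Y)^2\leq uCK^K$. By Lemma~\ref{lem:equi}\,(b), this bound holds for all boundary vertices $Y$ of $q:=1-p'^\dagger$.

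The field $q$ vanishes at infinitely many vertices by \eqref{eq:tight}. It is non-zero at each $Y\prec X\ot T_0$ with $p'_X=0$. So it is proper, of cost $c(p')$. Any branch of $q$ contains a neighbor of a boundary vertex. Applying Lemma~\ref{lem:tight} to $q$ proves the claim with $C'=u(uCK^K)^{1/2}$.
\end{proof}

\subsection{Extracting a cut}
\begin{Proposition}\label{prop:key}
Let $\kappa$ be the infimum of the costs of all cuts at all roots. Then $c(p)\geq\kappa$ for any proper field $p$.
\end{Proposition}
\begin{proof}
Let $\mu$ be the infimum of the costs of proper fields. By Lemma~\ref{lem:bound}, there is $C'$ such that for any $0<\delta<1$ some tight field $p$ on some $T$ has $c(p)\leq\mu+\delta$ and $d(T)\leq C'$. Decompose $\ov T\ot T=W_0\oplus\dots\oplus W_n$ into irreducibles, with $W_0=\one$. Let $q^0,\dots,q^n$ be the fields which Lemma~\ref{lem:flag} associates with $q:=p^\dagger\ot1_T$. By \eqref{eq:tight}, they all equal $1$ at the infinitely many vertices $Y_X$.

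By the conjugate equations, $q^0_Y=1$ if and only if $p^\dagger_Y=1$. This fails for each $Y\prec X\ot T$ with $p_X=0$. Hence, $q^0$ is the field of a cut.

Now let $j\geq1$, let $X$ be a tight vertex and choose an irreducible $Y$ and $0\neq s\in\Hom(Y_X,Y\ot W_j)$. Since $Y_X\ot\ov T$ is irreducible, $\Hom(Y_X,Y_X\ot\ov T\ot T)$ is one-dimensional. It is exhausted by $W_0$, so that $Y\not\cong Y_X$ and thus $p_{X,Y}=0$. Write $s=(s'\ot1_T)(1\ot R)$, where $R$ is the coevaluation and $s'\in\Hom(X,Y\ot\ov T)$. Then $p^\dagger_Ys'=0$. So the range of $s$ lies in $Y\ot W_j$ and is orthogonal to $q_Y$, whence $q^j_Y\neq1$. As $X$ varies, infinitely many $Y$ occur. Therefore, $1-q^j$ is proper.

Lemma~\ref{lem:flag} now yields
\[
\kappa+(d(T)^2-1)\mu\leq d(T)^2c(q)\leq d(T)^2(\mu+\delta).
\]
That is to say $\kappa\leq\mu+C'^2\delta$, and $\delta$ was arbitrary.
\end{proof}

\section{Splittings of multi-ended categories}\label{sec:split}
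In Sections~\ref{sec:cheap}--\ref{sec:arrows}, let $\cC$ be multi-ended.

\subsection{The cheapest cuts}\label{sec:cheap}
Call cuts at $P$ and $P'$ \emph{equivalent} if an invertible object of $\cC(P,P')$ carries one to the other. We use the theorem of Izumi and Kosaki \cite{IK} that any given object carries only finitely many irreducible Q-system structures up to unitary isomorphism.

\begin{Lemma}\label{lem:finite}
For any frame whose only left root is $N$, there is $\delta>0$ such that, up to equivalence, only finitely many cuts cost less than $\kappa+\delta$. In particular, $\kappa$ is attained and is isolated among the costs of cuts.
\end{Lemma}
\begin{proof}
Otherwise, there are pairwise inequivalent cuts $E_j$ at roots $P_j$ with $c(E_j)<\kappa+1$ and $c(E_j)\to\kappa$. By \eqref{eq:cost}, any edge between $X\in E_j^+$ and $Y\in E_j^-$ contributes at least $d(X)d(Y)\geq1$. So neither side of $E_j$ has a finite connected component, since moving one across would bring the cost below $\kappa$. Also, boundary vertices have bounded dimension. After amplifying $P_j$, we may therefore assume that $N\subseteq P_j$, with bounded index, and that $L^2(P_j)$ is a boundary vertex.

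As an object of $\cC$, $L^2(P_j)$ has a bounded number of summands. Along a subsequence, it is $S\oplus S_j$, where $S$ is fixed and the distance from $\one$ to the summands of $S_j$ in $\Gamma_N$ tends to infinity. For large $j$, neither $S\ot S$ nor $\ov S$ shares a summand with $S_j$. Then $S=L^2(R_j)$ for an intermediate factor $N\subseteq R_j\subseteq P_j$. By \cite{IK}, we may assume that the inclusion $N\subseteq R_j$ is one fixed inclusion $N\subseteq R$.

Let $\Phi_j(Y):=Y\ot_RL^2(P_j)$. For any $Y,Y'\in\cC(N,R)$,
\[
\Hom(\Phi_jY,\Phi_jY')\cong\Hom(Y,Y')\oplus\Hom(Y,Y'\ot_RS_j).
\]
The last space vanishes for large $j$, because $Y'\ot_RS_j\prec Y'\ot_NS_j$ as $N$-$N$-bimodules. Thus, for any radius and all large $j$, the functor $\Phi_j$ identifies the ball around $L^2(R)$ in $\Gamma_R$ with the ball around $L^2(P_j)$ in $\Gamma_{P_j}$. It preserves multiplicities and multiplies dimensions by $[P_j:R]^{1/2}$.

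Along a further subsequence, the pullbacks of the $E_j$ converge pointwise to a partition $E$ of $\Gamma_R$. Its sides are non-empty and have no finite components, and $c(E)\leq\liminf c(E_j)/[P_j:R]$. So $E$ is a cut. From $c(E)\geq\kappa>0$ it follows that $[P_j:R]\to1$. As there are no index values between $1$ and $2$, we get $P_j=R$ for large $j$. The edges between $E^+$ and $E^-$ then already contribute at least $\kappa$ to $c(E_j)$, so $E_j$ has no others. Hence, $E_j=E$ for large $j$, a contradiction.
\end{proof}

\subsection{A nested cut}
\begin{Notation}
Let $E$ be a cut at $P$ and let $V\in\Irr(P,P)$. Let $E^\alpha\ot1$ be the field on $V$ which is $1$ on $E^\alpha$ and $0$ elsewhere. Let $E^\beta_V$ be the field whose value at $X$ projects onto the summands of $X\ot V$ in $E^\beta$. It is the reflection of the field $E^\beta\ot1$ on $\ov V$. So both have cost $c(E)$. Their product is the \emph{corner} $C_{\alpha,\beta}(V)$, of \emph{volume}
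\[
\vol_{\alpha,\beta}(V):=\sum_Xd(X)^2\tr C_{\alpha,\beta}(V)_X=\sum_{X\in E^\alpha,\,Y\in E^\beta}\frac{d(X)d(Y)}{d(V)}\dim\Hom(Y,X\ot V).
\]
Note that $\vol_{\alpha,\beta}(V)=\vol_{\beta,\alpha}(\ov V)$ and that each non-zero term is at least $1$. Say that $V$ \emph{crosses} $E$ if all four volumes are infinite, and that $E$ is \emph{nested} if no $V$ does.
\end{Notation}

The corners have finite cost. By Lemma~\ref{lem:equi}\,(c), finiteness of a volume can thus be tested on the vertices of any single left root. So it is unaffected by the changes of frame in Remark~\ref{rem:frame}.

\begin{Lemma}\label{lem:far}
Let $E$ be a cut at a left root $P$. For almost all $V\in\Irr(P,P)$,
\[
\vol_{-\sigma(\ov V),-\sigma(V)}(V)=0<\vol_{\sigma(\ov V),\sigma(V)}(V).
\]
\end{Lemma}
\begin{proof}
Choose $r$ such that all boundary vertices of $E$ are within distance $r$ of $L^2(P)$. Let both $V$ and $\ov V$ have distance greater than $2r$ from $L^2(P)$. For any boundary vertex $X$ of $E$, the summands of $X\ot V$ are within distance $r$ of $V$ and thus on the side $\sigma(V)$. This proves the inequality and shows that $p:=E_V^{-\sigma(V)}$ vanishes at $X$.

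Any boundary vertex of $p$ is a summand of $Y\ot\ov V$ for some boundary vertex $Y$ of $E$. It is therefore on the side $\sigma(\ov V)$. Any vertex on the other side is joined within that side to a boundary vertex of $E$. By Lemma~\ref{lem:equi}\,(c), $p$ vanishes there.
\end{proof}

\begin{Proposition}\label{prop:nested}
There is a nested cut at some root.
\end{Proposition}
\begin{proof}
Take a frame $\cU$ whose only left root is $N$. Let $E_1,\dots,E_s$, at roots $P_1,\dots,P_s$, represent its cuts of minimal cost $\kappa$. By Lemma~\ref{lem:far}, only finitely many objects cross each $E_i$. For each of them and each of its corners, choose a vertex in $\Irr(N,P_i)$ at which the corner is non-zero. Let $\cU_1$ consist of these bimodules, one further element of each $\Irr(N,P_i)$, and all their conjugates.

Let $\cU'$ consist of $\cU_1$ and $n$ copies of $\cU$. It is a frame with left roots $N,P_1,\dots,P_s$. Denote its data by $c'$, $\kappa'$ and $u'$. The number $u'$ does not depend on $n$. Extending $E_1$ shows that $\kappa'\leq n\kappa+O(1)$. Choose a cut $E$ with $c'(E)<\kappa'+1/u'$. Its restriction to the left root $N$ has $\cU$-cost at most $\kappa+O(1/n)$. For large $n$, by Lemma~\ref{lem:finite}, we may assume that $E$ is a cut at some $P_i$ and restricts to $E_i$.

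Suppose that $V$ crosses $E$. Let $\alpha:=\sigma(L^2(P_i))$ and $\beta:=\sigma(V)$, and let $p:=E^\alpha\ot1$ and $q:=E^\beta_V$. The corners $p(1-q)$ and $(1-p)q$ are proper. By Lemma~\ref{lem:cost}\,(a), term by term,
\begin{equation}\label{eq:sub}
c'(p(1-q))+c'((1-p)q)\leq c'(p)+c'(q)=2c'(E).
\end{equation}
Let $U\in\cU_1$ be the vertex chosen for $C_{-\alpha,-\beta}(V)$, and consider the term of $U$ and $X=L^2(P_i)$. We have $p_X=q_X=1$, whereas $p_U=0$ and $\lambda:=\tr q_U\leq1-d(U)^{-2}$. The ranks on the left of \eqref{eq:sub} are $0$ and $\lambda$. Those on the right are $1$ and $1-\lambda$. So the two sides differ by at least $2d(U)(1-\lambda)\geq2/u'$. With Proposition~\ref{prop:key}, we get $2\kappa'\leq2c'(E)-2/u'<2\kappa'$, which is absurd.
\end{proof}

\subsection{From a nested cut to a splitting}\label{sec:arrows}
\begin{Assumptions}
Let $E$ be a nested cut at a left root $P$ and let $\cD:=\cC(P,P)$. In this subsection, $V$, $W$, $Z$ and their variants are irreducible objects of $\cD$.
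\end{Assumptions}

\begin{Definition}
Say that $V$ has the \emph{arrow} $\alpha\to\beta$ if $\vol_{\alpha,-\beta}(V)$ is finite and at most $\vol_{-\alpha,\beta}(V)$. Call $V$ \emph{strict} if it has only one arrow.
\end{Definition}

\begin{Lemma}\label{lem:arrows}
\begin{enumerate}
\item Each $V$ is strict or has exactly two arrows, $\alpha\to\beta$ and $-\alpha\to-\beta$.
\item If $V\colon\alpha\to\beta$, then $\ov V\colon-\beta\to-\alpha$.
\item Almost all $V$ are strict, with the arrow $-\sigma(\ov V)\to\sigma(V)$.
\item If $V\colon\alpha\to\beta$ and $W\colon\beta\to\gamma$ and $Z\prec V\ot W$, then $Z\colon\alpha\to\gamma$. If $V$ or $W$ is strict, so is $Z$.
\item For any vertex $X$ there is $\delta$ such that all strict summands of $\ov X\ot X$ have the arrow $-\delta\to\delta$.
\end{enumerate}
\end{Lemma}
\begin{proof}
An arrow exists because $E$ is nested. Two different corners of finite volume cannot share their first or their second index, because $E^+$ and $E^-$ are infinite. That proves (a). Part (b) is clear, and (c) is Lemma~\ref{lem:far}.

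(d) Write $V\colon\alpha\rightsquigarrow\beta$ if $\vol_{\alpha,-\beta}(V)$ is finite. These weak arrows evidently compose and satisfy (b). So $Z\colon\alpha\rightsquigarrow\gamma$, and the first claim holds unless also $Z\colon-\alpha\rightsquigarrow-\gamma$. In that case, $V\prec Z\ot\ov W$ and $W\prec\ov V\ot Z$ give $V\colon-\alpha\rightsquigarrow-\beta$ and $W\colon-\beta\rightsquigarrow-\gamma$. Then $a:=E^\beta_V-E^\alpha\ot1$ and $b:=E^\gamma_W-E^\beta\ot1$ are finitely supported, and
\[
i(a):=\sum_Xd(X)^2\tr a_X=\vol_{-\alpha,\beta}(V)-\vol_{\alpha,-\beta}(V)\geq0.
\]
Likewise, $i(b)\geq0$. With normalized partial traces, we have the handle slide identity
\[
\sum_Xd(X)^2(\tr_X\ot\mathrm{id})(b_{X\ot V})=1_V\ot\sum_Yd(Y)^2(\tr_Y\ot\mathrm{id})(b_Y)=i(b)\,1_{V\ot W}.
\]
Indeed, for fixed $Y$, bending orthonormal bases of isometries $Y\to X\ot V$ gives morphisms $v\colon\ov X\to V\ot\ov Y$ with $\sum_{X,v}d(X)vv^*=d(Y)1$. Now, $E^\gamma_Z-E^\alpha\ot1$ is the compression of $a_X\ot1+b_{X\ot V}$ to $X\ot Z$. Hence, $\vol_{-\alpha,\gamma}(Z)-\vol_{\alpha,-\gamma}(Z)=i(a)+i(b)\geq0$, which proves the first claim.

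If $Z$ is not strict, then the first claim, applied to $V\prec Z\ot\ov W$ and $W\prec\ov V\ot Z$, gives second arrows of $V$ and $W$.

(e) Recall that $\ov X\ot X\cong L^2(M_X)$. If a strict summand had an arrow $\delta\to\delta$, all summands of its tensor powers would be strict by (d). That contradicts Lemma~\ref{lem:star}\,(b), since $\one$ is not strict. If strict summands with the arrows $-\to+$ and $+\to-$ both occurred, then Lemma~\ref{lem:star}\,(c) would produce one with the arrow $-\to-$.
\end{proof}

Call $V_1\ot\dots\ot V_n$ a \emph{chain} if the $V_i$ are strict and the target of each arrow is the source of the next. Call a strict $V$ \emph{elementary} if it is not contained in any chain of length two.

\begin{Lemma}\label{lem:chains}
Any strict $V$ is contained in a chain of elementary objects.
\end{Lemma}
\begin{proof}
It suffices to bound the length $n$ of a chain containing $V$, since the members of a longest one are elementary. Choose $W_1=V_1$ and $W_{j+1}\prec W_j\ot V_{j+1}$ with $W_n=V$. For $j<n$, there is $W'_j\prec V_{j+1}\ot\dots\ot V_n$ with $V\prec W_j\ot W'_j$. Then $W_j$ and $\ov{W'_j}$ are strict with opposite targets, and $\ov{W'_j}\prec\ov V\ot W_j$. By Lemma~\ref{lem:arrows}\,(c) and Remark~\ref{rem:frame}, this confines the $W_j$ to a finite set depending only on $V$.

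They are also distinct. If $W_i=W_j$ with $i<j$ and with target $\delta$, then some $Z\prec V_{i+1}\ot\dots\ot V_j$ would be a strict summand of $\ov{W_i}\ot W_i$ with the arrow $\delta\to\delta$. That contradicts Lemma~\ref{lem:arrows}\,(e).
\end{proof}

Let $\cV_{\alpha\beta}$ consist of the direct sums of elementary objects with the arrow $-\alpha\to\beta$ and of non-strict objects with the arrow $\alpha\to\beta$. Then $\ov{\cV_{\alpha\beta}}=\cV_{\beta\alpha}$.

\begin{Lemma}\label{lem:vertex}
$\cV_{\alpha\beta}\ot\cV_{\beta\gamma}\subseteq\cV_{\alpha\gamma}$.
\end{Lemma}
\begin{proof}
Let $V\in\cV_{\alpha\beta}$ and $W\in\cV_{\beta\gamma}$ and $Z\prec V\ot W$. Lemma~\ref{lem:arrows} is used throughout.

\step{Case 1.} Let $W$ be non-strict. If $V$ is non-strict too, the claim is clear. Otherwise, $Z$ is strict with the arrow $-\alpha\to\gamma$. If $Z$ were contained in a chain $Z_1\ot Z_2$, then $V\prec Z_1\ot(Z_2\ot\ov W)$ would not be elementary. The case of non-strict $V$ follows by conjugation.

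\step{Case 2.} Let $V\colon-\alpha\to\beta$ and $W\colon-\beta\to\gamma$ be elementary. Recall that $W\prec\ov V\ot Z$ and $V\prec Z\ot\ov W$. The arrow $\alpha\to-\gamma$ is impossible for $Z$, as it would give $W\colon-\beta\to-\gamma$. If $Z$ has the arrow $\alpha\to\gamma$ or $-\alpha\to-\gamma$, then it is non-strict, because $W$ respectively $V$ is elementary. Hence, $Z\in\cV_{\alpha\gamma}$ in those cases.

It remains to see that $Z$ is elementary if it is strict with the arrow $-\alpha\to\gamma$. Suppose that $Z\prec Z_1\ot Z_2$ for strict $Z_1\colon-\alpha\to\delta$ and $Z_2\colon\delta\to\gamma$. Then $\ov{Z_1}\ot V$ and $Z_2\ot\ov W$ share an irreducible summand $S$, and
\[
V\prec Z_1\ot S,\qquad Z_2\prec S\ot W,\qquad W\prec\ov S\ot Z_2.
\]
The first two relations exclude the arrows $\delta\to-\beta$ and $-\delta\to-\beta$ for $S$. So $S$ is strict with target $\beta$. If its source is $\delta$, then $V$ is not elementary. If it is $-\delta$, then $W$ is not.
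\end{proof}

\begin{Proposition}\label{prop:split}
$\cD$ has a splitting over a fusion subcategory.
\end{Proposition}
\begin{proof}
By Lemma~\ref{lem:arrows}, the non-strict objects span a fusion subcategory $\cF'$. Those with the arrow $+\to+$ span a fusion subcategory $\cF$.

\step{Case 1.} If $\cF=\cF'$, use the categories $\cV_{\alpha\beta}$ above. Lemmas~\ref{lem:vertex} and~\ref{lem:chains} give (S1) and (S2). Any reduced word is a chain, so its summands are strict. That is (S3). Both targets occur among strict objects by Lemma~\ref{lem:arrows}\,(c), and hence among elementary ones. That is (S4).

\step{Case 2.} If $\cF\neq\cF'$, keep $\cV_{++}$ but replace $\cV_{--}$ by $\cF'$, and $\cV_{+-}$ and $\cV_{-+}$ by $0$. Then (S1) holds. The irreducibles of $\cF'$ outside $\cF$ have the arrows $+\to-$ and $-\to+$. So, by Lemma~\ref{lem:vertex}, each elementary object is a summand of an object of $\cF'\ot\cV_{++}\ot\cF'$. This gives (S2) and (S4). A reduced word is either a single letter from $\cF'$ or has composable arrows and at least one strict letter. That gives (S3).
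\end{proof}

\subsection{Synthesis}
\begin{proof}[Proof of the main result]
Propositions~\ref{prop:nested} and~\ref{prop:split} show that (1) implies (2), and Proposition~\ref{prop:coh} deals with (3). Assume that $\cD=\cC(P,P)$ has a splitting.

By (S1), the product of a letter or an object of $\cF$ with a reduced word whose last index is $\beta$ is a sum of reduced words with last index $\beta$ and of objects of $\cF$. Let $I^\beta$ be the set of summands of reduced words with last index $\beta$. By (S2), the sets $I^+$, $I^-$ and $\Irr\cF$ cover $\Irr\cD$. They are disjoint by (S3). For instance, if $w$ and $w'$ have opposite last indices, then $w\ot\ov{w'}$ is reduced. Choose a frame with the left root $P$ consisting of letters and objects of $\cF$. Then any edge leaving $I^+$ ends in the finite set $\Irr\cF$.

By (S4), there is a reduced word $w$ with first index $-$ and last index $+$. All its powers are reduced. Let $J\subseteq I^+$ be the set of their summands. Passing from $X$ to $Y$ with probability $\dim\Hom(Y,X\ot w)\,d(Y)/(d(X)d(w))$ preserves the measure $d(X)^2$ and never leaves $J$. If $J$ were finite, this walk could not enter $J$ from outside either. But it does, from $\one$. So $J$ is infinite, and so is $\ov J\subseteq I^-$. Thus, $I^+$ is one side of a cut, and (1) holds by Remark~\ref{rem:frame}.
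\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:A}]
Let $T$ be $L^2(M)$ as an $N$-$M$-bimodule. By assumption, it is not a tensor product of two non-invertible bimodules. Suppose that the category $\cC$ generated by $T\ot\ov T$ is multi-ended. Take a nested cut $E$ at $P$, in a frame having $P$, $N$ and $M$ as left roots. Consider the connected graph on $\Irr(M,P)\sqcup\Irr(N,P)$ with the edges $Y\prec T\ot X$. Call a vertex $X$ \emph{neutral} if $\ov X\ot X\in\cF'$. Otherwise, call the sign $\delta$ of Lemma~\ref{lem:arrows}\,(e) its \emph{type}.

\step{Step 1. Both types occur.} No edge has two neutral endpoints. Otherwise, every power of $T\ot\ov T$ would be contained in an object of $Y\ot\cF'\ot\ov Y$, and $\cC$ would be finite. So each side of $E$ contains infinitely many non-neutral vertices. Let $X\in E^{-\delta}$ have type $\delta$, as witnessed by a strict $W\prec\ov X\ot X$. Then $X\prec X\ot W$, so $C_{-\delta,-\delta}(W)$ is non-zero at $X$. This corner has finite support for every $W\colon-\delta\to\delta$, and it vanishes for almost all such $W$ by Lemma~\ref{lem:far}. Hence, the type of almost every non-neutral vertex is its side.

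\step{Step 2. Only one type occurs.} For any vertex $X$, the part of $L^2(M_X)$ in $\cF'$ is $L^2(P_X)$ for an intermediate factor $P\subseteq P_X\subseteq M_X$. Write $X=X_0\ot x$, where $X_0$ is $X$ as a right $P_X$-module and $x$ is $L^2(P_X)$ as a $P_X$-$P$-bimodule. Then $X$ is neutral if and only if $X_0$ is invertible.

Let $Y=Y_0\ot y$ and $X=X_0\ot x$ be the endpoints of an edge, and suppose that they do not have a common type. All common summands of $\ov Y\ot Y$ and $\ov X\ot X$ then lie in $\cF'$. By Frobenius reciprocity, the inclusion $\End(y\ot\ov x)\to\End(Y\ot\ov X)$ is bijective. Since $T\prec Y\ot\ov X$, it follows that $T\cong Y_0\ot t\ot\ov{X_0}$ for some $t\prec y\ot\ov x$. At least two of these three factors are invertible. So exactly one endpoint is neutral and $t$ is invertible. If $X$ is the neutral one, then $T\ot X\cong Y_0\ot t\ot x\cong Y$. If $Y$ is, then likewise $\ov T\ot Y\cong X$.

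Thus, neutral vertices have only one neighbor, and adjacent non-neutral vertices have the same type. As the graph is connected, this contradicts Step 1.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
By torsion-freeness, any category Morita equivalent to $\Rep G$ is equivalent to $\Rep G$. Any fusion subcategory is trivial, because its coefficients form a finite-dimensional ergodic $G$-algebra with a character. So $\Rep G$ splits over the trivial category.

Let $w$ and $w'$ be reduced words with first letters $V$ and $V'$. By (S1), $\ov w\ot w'$ is a sum of reduced words unless $V$ and $V'$ are isomorphic and of the same type. In that case, there is one additional summand, obtained by cancelling $\ov V\ot V'$. By (S3) and induction, $\Hom(w,w')$ is one-dimensional if $w=w'$ and zero otherwise. In the amalgam case, this is the description of the irreducible representations of a free product in \cite{Wa}.
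\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Suppose that $G$ has an irreducible representation on a space of dimension greater than one. Let $T$ be one for which this dimension is least. Any sub-Q-system of $T\ot\ov T$ is of the form $Y\ot\ov Y$. As $T$ is a left module over it, $T\cong Y\ot Z$ for some representation $Z$. By minimality, $Y$ or $Z$ is one-dimensional. So the subfactor defined by $T\ot\ov T$ has no proper intermediate subfactor.

Let $B\subseteq\C[\widehat G]$ be the Hopf $*$-subalgebra generated by the coefficients of $T\ot\ov T$. By Corollary~\ref{cor:A} and Proposition~\ref{prop:coh}, $\operatorname{Ext}^1_B(\C,B)=0$. Passing to a Hopf subalgebra of a cosemisimple Hopf algebra does not increase the cohomological dimension \cite[Proposition~3.1]{Bic}. Hence, the augmentation ideal of $B$ is projective, and it is finitely generated. The functor $\operatorname{Ext}^1_B(\C,\cdot)$ is therefore right exact and commutes with direct sums. So it vanishes, and $\C$ is projective. Then $B$ contains a non-zero integral and is finite-dimensional. But $\Rep G$ has no non-trivial fusion subcategory, a contradiction.

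Thus, $\widehat G$ is a torsion-free group of cohomological dimension at most one over $\C$. By \cite{Du}, any group of cohomological dimension at most one over a field acts on a tree with finite stabilizers. So $\widehat G$ is free.
\end{proof}

\begin{Remark}
Both sides of the dichotomy occur among the quantum groups treated in \cite{Ma}. By the fusion rules in \cite{Ba}, $\Rep U_n^+$, $n\geq2$, has a splitting of HNN type over the trivial category. If $v$ is the fundamental representation, then $\cV_{+-}$ is spanned by the summands of the objects $v\ot(\ov v\ot v)^{\ot k}$. In contrast, for any $G$ with $U_n\subseteq G\subseteq U_n^+$, easy or not, $v\ot\ov v$ has only two summands. By Corollary~\ref{cor:A}, the dual of the projective version of $G$ has vanishing first cohomology with regular coefficients.
\end{Remark}

\begin{Remark}
As for groups, the theorem provides one splitting and does not say when iterated splitting terminates. In particular, the discrete quantum groups of cohomological dimension one which have torsion are not classified here.
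\end{Remark}

\end{document}
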